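\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage{hyperref}

\declaretheorem[name=Theorem,numberwithin=section]{theorem}
\declaretheorem[name=Lemma,sibling=theorem]{lemma}
\declaretheorem[name=Proposition,sibling=theorem]{proposition}
\declaretheorem[name=Definition,sibling=theorem,style=definition]{definition}
\declaretheorem[name=Remark,sibling=theorem,style=remark]{remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\db}{\bar\partial}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Stable minimal surfaces in spheres with positive curvature operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
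\maketitle

\begin{abstract}
We show that a positive curvature operator does not force closed minimal surfaces to be unstable. More precisely, for each $n\geq 76$, every compact Riemann surface of genus at least two embeds conformally as a strictly stable minimal surface in a Riemannian $n$-sphere with positive curvature operator. The metric can be taken arbitrarily close to the round one in the $C^1$ topology, and there are examples already in dimension $16$. Minimal spheres and tori are always unstable under this curvature condition, so the restriction on the genus is sharp.
\end{abstract}

\section{Introduction}

This paper concerns the question of whether positive curvature forces closed minimal surfaces to be unstable. A closed minimal submanifold is \emph{stable} if the second variation of its volume is non-negative, and \emph{strictly stable} if the second variation is positive along every nonzero normal vector field. For example, an equatorial $2$-sphere in a round sphere is unstable, because pushing it toward a pole shrinks it.

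In dimension one and in codimension one there are classical answers. J.\,L.~Synge showed that closed geodesics are unstable in orientable even-dimensional manifolds of positive sectional curvature \cite{Synge}, and J.~Simons showed that two-sided closed minimal hypersurfaces are unstable when the Ricci curvature is positive \cite{Simons}. Round spheres contain no stable minimal submanifolds at all \cite{Simons,LawsonSimons}, and R.~Howard and S.\,W.~Wei proved the same for all metrics sufficiently close to the round one in the $C^2$ topology \cite{HowardWei}. On the other hand, positively curved spheres can contain stable objects of odd dimension. W.~Ziller found a stable closed geodesic in a homogeneous $3$-sphere \cite{Ziller}, H.\,Y.~Cheng constructed stable geodesic nets and stable closed geodesics in convex hypersurfaces \cite{ChengNets,ChengGeodesics}, and F.~Torralbo and F.~Urbano found stable odd-dimensional submanifolds of Berger spheres \cite{TorralboUrbano}.

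For surfaces, the counterpart of Synge's theorem is due to M.~Micallef and J.\,D.~Moore: minimal $2$-spheres are unstable in manifolds of positive isotropic curvature \cite{MicallefMoore}. This applies in particular when the curvature operator is positive, and it is the basis of their sphere theorem. The proof varies the surface along holomorphic vector fields, which need not exist in higher genus. The known extensions to positive genus bound the size of a stable surface without ruling it out. A.~Fraser proved that large covers of a minimal torus are unstable \cite{Fraser}, Fraser and R.~Schoen bounded the systole of stable tori \cite{FraserSchoen}, and C.~Li and Y.~Wang have recently obtained systolic estimates that also cover higher genus \cite{LiWang}. Stable tori do occur in products of a circle with a spherical space form, which have positive isotropic curvature (see \cite{FraserSchoen}). But these manifolds are not simply connected, and their curvature operators are not positive. To our knowledge it has remained open whether a simply connected manifold with positive curvature operator, or even with positive isotropic curvature, can contain a closed stable minimal surface.

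We prove that it can. Let $g_0$ denote the round metric on $S^n$, whose curvature operator is the identity.

\begin{restatable}[Main result]{theorem}{ThmMain}
\label{thm:main}
Let $\Sigma$ be a compact Riemann surface of genus $\gamma\geq2$, let $n\geq76$, and let $\varepsilon>0$. Then there is a smooth Riemannian metric $g$ on $S^n$ such that:
\begin{enumerate}
\item the eigenvalues of the curvature operator of $g$ lie in $(0,1+\varepsilon)$;
\item $\norm{g-g_0}_{C^1}<\varepsilon$;
\item $\Sigma$ embeds conformally in $(S^n,g)$ as a strictly stable minimal surface.
\end{enumerate}
If $\Sigma$ is a smooth plane curve of degree at least $15$, then the same holds for $n=16$.
\end{restatable}

The theorem is sharp in two respects. By the result of Howard and Wei, $C^1$ cannot be replaced by $C^2$. Moreover, minimal spheres and tori are unstable whenever the curvature operator is positive (Proposition~\ref{prop:lowgenus}). Hence \emph{a closed orientable surface occurs as a stable minimal surface in some manifold with positive curvature operator if and only if its genus is at least two.} We do not claim that the dimensions are optimal. The smallest curvatures of our metrics are close to zero, so the theorem does not bear on the conjecture of H.\,B.~Lawson and Simons about $1/4$-pinched manifolds \cite{LawsonSimons}.

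\subsection{Twisting the normal bundle}

We start with a \emph{superminimal} surface in $S^4$, which R.~Bryant showed to exist in every conformal class \cite{Bryant}. Its normal bundle $P$ is a holomorphic line bundle, and its second variation is
\begin{equation}
\label{eq:superminimal}
2\norm{\db V}^2-2\norm{V}^2
\end{equation}
(see \cite{Ejiri,MontielUrbano}). The negative term comes from the curvature of the \emph{mixed planes}, those spanned by a tangent vector and a normal vector. This curvature can be lowered almost to zero along the surface by a $C^1$-small change of metric. What remains is a non-negative form that vanishes on the holomorphic sections of $P$, and these must be removed.

To do so we place $S^4$ in $S^n$ and twist the normal connection twice. First we give the new normal directions a flat connection whose holonomy fixes no vector. This is the mechanism by which Cheng stabilizes geodesics in nearly flat regions \cite{ChengNets,ChengGeodesics}. It produces a flat bundle $W$ without holomorphic sections. Then we deform $P\oplus W$, by an amount $\eta$, into a non-split extension of $P$ by $W$. The obstruction to lifting a holomorphic section of $P$ lies in $H^1(W)$, which has dimension $(\gamma-1)\operatorname{rank}W$. So if $\gamma\geq2$ and the rank is large, every section is obstructed, and the second variation gains a term of order $\eta^2$.

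\subsection{Keeping the curvature operator positive}

The difficulty is that twisting creates off-diagonal entries in the curvature operator, through the equations of Codazzi and Ricci. For the operator to stay positive, the mixed curvatures must be large enough to dominate these entries, and this costs stability. The extension alone has a cost of order $\eta^2$, the same as the gain. We cancel this cost by shrinking the second fundamental form slightly and correcting the connection on $P$. After that, mixed curvatures of size $\eta^3$ in the directions of $P$ are enough.

\subsection{Organizational structure}

Section~\ref{sec:defs} fixes our conventions. Section~\ref{sec:properties} treats spheres and tori and computes the second variation for complex normal bundles. Section~\ref{sec:construction} constructs the twisted bundle and a positive curvature tensor compatible with it, and deduces Theorem~\ref{thm:main}. The two appendices supply the superminimal surfaces and the changes of metric.

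\section{Definitions for Minimal Surfaces}
\label{sec:defs}

We write $R(X,Y)=\nabla_X\nabla_Y-\nabla_Y\nabla_X-\nabla_{[X,Y]}$ and $R(X,Y,Z,U)=\ip{R(X,Y)U,Z}$. A \emph{curvature tensor} on a Euclidean vector bundle is a smooth $4$-tensor with the algebraic symmetries of $R$, including the first Bianchi identity. We identify it with its \emph{curvature operator}, the symmetric form $R(X\wedge Y,Z\wedge U)=R(X,Y,Z,U)$ on bivectors.

Throughout, $\Sigma$ is a closed, connected, oriented Riemannian surface of genus $\gamma$ and Gauss curvature $K$. We denote by $j$ its complex structure and by $e_1$, $e_2=je_1$ a local orthonormal frame. The symbol $\norm{\cdot}$ without a subscript is the $L^2$ norm on $\Sigma$.

\subsection{Normal data and stability}

\begin{definition}
\emph{Normal data} on a Euclidean vector bundle $N\to\Sigma$ consist of a metric connection $\nabla$ on $N$ and a trace-free symmetric bilinear map $A:T\Sigma\times T\Sigma\to N$. For $V\in N$ we define $A^V$ by $\ip{A^VX,Y}=\ip{A(X,Y),V}$.
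\end{definition}

A minimal isometric immersion of $\Sigma$ has normal data given by its normal connection and its second fundamental form. By the equations of Gauss, Codazzi and Ricci, they determine the $2$-form $\Omega=R(e_1,e_2,\cdot,\cdot)$ on $T\Sigma\oplus N$:
\begin{align}
\Omega(e_1,e_2)&=K+\tfrac12|A|^2,\label{eq:gauss}\\
\Omega(V,X)&=\ip{(\nabla_{e_1}A)(e_2,X)-(\nabla_{e_2}A)(e_1,X),V},\label{eq:codazzi}\\
\Omega(V',V)&=\ip{R^\nabla(e_1,e_2)V-A(e_1,A^Ve_2)+A(e_2,A^Ve_1),V'}.\label{eq:ricci}
\end{align}
Here $X$ is tangent, $V$ and $V'$ are normal, and $R^\nabla$ is the curvature of $\nabla$. For arbitrary normal data we take these formulas as the definition of $\Omega$.

\begin{definition}
A curvature tensor $R$ on $T\Sigma\oplus N$ is \emph{compatible} with $(\nabla,A)$ if $R(e_1,e_2,\cdot,\cdot)=\Omega$. The \emph{index form} of $(\nabla,A,R)$ is the quadratic form on sections of $N$ given by
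\begin{equation}
\label{eq:index}
Q(V)=\int_\Sigma|\nabla V|^2-|A^V|^2-\sum_{a=1}^2R(e_a,V,e_a,V).
\end{equation}
\end{definition}

For a minimal immersion, $Q$ is the second variation of area. Thus strict stability means that $Q$ is positive definite.

\subsection{Complex normal data}

Suppose that $N$ is a Hermitian bundle and $\nabla$ is unitary; $\ip{\cdot,\cdot}$ will still denote the real inner product. The operator $\db V(X)=\frac12(\nabla_XV+i\nabla_{jX}V)$ makes $N$ a holomorphic bundle, with cohomology groups $H^0(N)$ and $H^1(N)$. The endomorphism $\Theta=iR^\nabla(e_1,e_2)$ is Hermitian, and $\int_\Sigma\operatorname{tr}\Theta=2\pi\deg N$. For a $1$-form $\alpha$ we put $|\alpha|^2=|\alpha(e_1)|^2+|\alpha(e_2)|^2$. Integration by parts gives the Bochner--Kodaira identity
\begin{equation}
\label{eq:bochner}
\norm{\nabla V}^2=2\norm{\db V}^2+\int_\Sigma\ip{\Theta V,V}.
\end{equation}

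We say that $A$ is \emph{complex bilinear} if $A(jX,Y)=iA(X,Y)$. An immersion in $S^4$ is \emph{superminimal} if its normal bundle has an orthogonal complex structure for which $A$ is complex bilinear. Such an immersion is minimal.

\section{Properties of Stable Minimal Surfaces}
\label{sec:properties}

\subsection{Spheres and tori are unstable}

The next proposition explains the restriction on the genus, and is not used in the construction. The case of spheres goes back to \cite{MicallefMoore}. The case of tori follows by combining their formula with the comparison between area and energy of N.~Ejiri and Micallef \cite{EjiriMicallef}; we include the argument for completeness.

\begin{proposition}
\label{prop:lowgenus}
Let $M$ be a Riemannian manifold of dimension $n\geq3$ with positive curvature operator. If $\gamma\leq1$, then every minimal immersion $f:\Sigma\to M$ is unstable.
\end{proposition}

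\begin{proof}
In this proof we extend the metric and $R$ complex multilinearly. Let $E=f^*TM\otimes\C$ and $e=(e_1-ie_2)/\sqrt2$. Minimality implies that $e$ spans a holomorphic subbundle $T\subset E$. The Hermitian extension of the second variation of energy is \cite{MicallefMoore}
\[
I(u)=2\int_\Sigma|\nabla_{\bar e}u|^2-R(e,u,\bar e,\bar u).
\]
The energy density of a map exceeds its area density by $\frac12(s_1-s_2)^2$, where $s_1,s_2$ are the singular values of the differential. Differentiating twice gives $Q(u^\perp)=I(u)-4\int_\Sigma|\ip{\nabla_eu,e}|^2$ for real $u$. Applying this to the real and imaginary parts of a complex $u$, we get
\begin{equation}
\label{eq:lowgenus}
Q(\operatorname{Re}u^\perp)+Q(\operatorname{Im}u^\perp)\leq2\int_\Sigma|\nabla_{\bar e}u|^2-|\ip{\nabla_{\bar e}u,\bar e}|^2-R(e,u,\bar e,\bar u).
\end{equation}
If $u$ represents a nonzero holomorphic section of $E/T$, then $\nabla_{\bar e}u$ is a multiple of $e$, so the first two terms cancel. Since $e\wedge u\not\equiv0$, the right side of \eqref{eq:lowgenus} is then negative.

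It remains to find such a section. There is an exact sequence of holomorphic bundles
\[
0\to N\otimes\C\to E/T\to T^*\to0,
\]
and $N\otimes\C$ has degree zero. If $\gamma=0$, then $H^0(N\otimes\C)\neq0$ by the Riemann--Roch theorem. If $\gamma=1$, then either $H^0(N\otimes\C)\neq0$, or else $H^1(N\otimes\C)=0$ and a nonzero holomorphic $1$-form lifts to $E/T$.
\end{proof}

\subsection{The index form of complex normal data}

\begin{lemma}
\label{lem:complex}
Let $N$ be Hermitian and $\nabla$ unitary. Suppose that $A$ is complex bilinear, with values in a complex line subbundle $P\subset N$ which need not be parallel. Let $\Pi$ be the orthogonal projection onto $P$, and put
\[
\kappa=\tfrac12|A|^2,\qquad F=\Theta-\kappa\Pi.
\]
Then $\Omega(V',V)=\ip{-iFV,V'}$ for all $V,V'\in N$, and
\begin{equation}
\label{eq:complex}
\int_\Sigma|\nabla V|^2-|A^V|^2=2\norm{\db V}^2+\int_\Sigma\ip{FV,V}.
\end{equation}
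\end{lemma}

\begin{proof}
Let $a=A(e_1,e_1)$. Then $A(e_1,e_2)=ia$, $A(e_2,e_2)=-a$ and $\kappa=2|a|^2$. Hence
\begin{gather*}
|A^V|^2=2\ip{V,a}^2+2\ip{V,ia}^2=\kappa|\Pi V|^2,\\
A(e_1,A^Ve_2)-A(e_2,A^Ve_1)=2\ip{V,ia}a-2\ip{V,a}ia=-i\kappa\Pi V.
\end{gather*}
Substitute these into \eqref{eq:bochner} and \eqref{eq:ricci} respectively.
\end{proof}

For a superminimal immersion in the unit sphere $S^4$ with normal bundle $P$, we have $\Omega(e_1,e_2)=1$, and the other components of $\Omega$ vanish. Therefore
\begin{equation}
\label{eq:round}
\Theta=\kappa=1-K,\qquad \deg P=\frac{\operatorname{area}(\Sigma)}{2\pi}+2\gamma-2,
\end{equation}
and \eqref{eq:complex} recovers \eqref{eq:superminimal}.

\section{Constructing Stable Minimal Surfaces}
\label{sec:construction}

Most of the work in proving Theorem~\ref{thm:main} lies in the following statement about bundles over $\Sigma$, in which no ambient manifold has to be constructed.

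\begin{restatable}{theorem}{ThmModel}
\label{thm:model}
Let $\Sigma$ be a superminimally immersed surface in $S^4$ of genus $\gamma\geq2$, with normal bundle $P$. Let $m$ be an integer with $m(\gamma-1)\geq\dim H^0(P)$, and let $k\in\{0,3\}$. Give $N=P\oplus\C^m\oplus\R^k$ the normal data of $\Sigma$ in $S^{4+2m+k}$. Then for every $\varepsilon>0$ there are normal data on $N$ within $\varepsilon$ of these in $C^2$, and a compatible curvature tensor with eigenvalues in $(0,1+\varepsilon)$, whose index form is positive definite.
\end{restatable}

We fix $\Sigma$, $P$, $m$ and $k$ as in this statement until the end of its proof.

\subsection{Flat connections without parallel sections}

Since $\gamma\geq2$, there are two disjoint closed annuli in $\Sigma$ whose union has connected complement. For $a=1,2$, let $\alpha_a$ be a closed real $1$-form supported in the $a$th annulus, with integral $1$ across it. Let $L_1,L_2\in\mathfrak{so}(3)$ generate unit-speed rotations about two different axes. For $s\in(0,1)$, let $W$ and $Z$ be the trivial bundles $\C^m$ and $\R^k$ with the connections
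\[
d+is\alpha_1\qquad\text{and}\qquad d+s(\alpha_1L_1+\alpha_2L_2)
\]
respectively. (If $k=0$, then $Z=0$.) Both connections are flat, because the forms $\alpha_a$ are closed and have disjoint supports. They tend to the trivial connections as $s\to0$.

For each annulus there is a loop, based at a fixed point outside both annuli, that crosses it once and misses the other. The holonomies of these two loops have no common nonzero fixed vector in $W$ or in $Z$. So neither bundle has a nonzero parallel section. By \eqref{eq:bochner} and the Riemann--Roch theorem,
\begin{equation}
\label{eq:flat}
H^0(W)=0,\qquad\dim H^1(W)=m(\gamma-1).
\end{equation}
Also, for some $c>0$ depending on $s$,
\begin{equation}
\label{eq:gapZ}
\norm{\nabla z}^2\geq c\norm{z}^2\qquad\text{for all sections }z\text{ of }Z.
\end{equation}

\subsection{An extension without holomorphic sections}

\begin{lemma}
\label{lem:extension}
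There are a $(0,1)$-form $\beta$ with values in $\Hom_\C(P,W)$, satisfying $d^\nabla\beta=0$, and a constant $c>0$ such that
\begin{equation}
\label{eq:gap}
\norm{\db\xi}^2+\norm{\db w+\eta\beta\xi}^2\geq c\left(\eta^2\norm{\xi}^2+\norm{w}^2\right)
\end{equation}
for all $\eta\in(0,1]$ and all sections $\xi$ of $P$ and $w$ of $W$.
\end{lemma}

\begin{proof}
Let $\mathcal H=H^1(P^*\otimes W)$ and $h=\dim H^0(P)$. Multiplication by a nonzero $\xi\in H^0(P)$ is a map of sheaves $P^*\otimes W\to W$ which is injective and whose cokernel has finite support. Hence the induced map $\mathcal H\to H^1(W)$, $[\beta]\mapsto[\beta\xi]$, is surjective. By \eqref{eq:flat}, the set
\[
\{([\xi],[\beta])\in\mathbb P(H^0(P))\times\mathcal H\;:\;[\beta\xi]=0\}
\]
is therefore a vector bundle over $\mathbb P(H^0(P))$, of total dimension
\[
h-1+\dim\mathcal H-m(\gamma-1)<\dim\mathcal H.
\]
It cannot project onto $\mathcal H$. So some class $[\beta]$ has $[\beta\xi]\neq0$ for every nonzero $\xi\in H^0(P)$. Let $\beta$ be its harmonic representative. For a $(0,1)$-form on a Riemann surface, the equation $\db^*\beta=0$ is equivalent to $d^\nabla\beta=0$.

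The elliptic operator $(\xi,w)\mapsto(\db\xi,\db w+\beta\xi)$ is injective. Indeed, an element of its kernel has $\xi\in H^0(P)$ and $[\beta\xi]=0$, so $\xi=0$, and then $w\in H^0(W)=0$. This proves \eqref{eq:gap} for $\eta=1$. For general $\eta$, apply that case to $(\eta\xi,w)$ and use $\eta\leq1$.
\end{proof}

\subsection{The twisted normal data}

Let $\nabla$ be the direct sum connection on $N=P\oplus W\oplus Z$. Let $A$ be the second fundamental form of $\Sigma$, put $\kappa=\frac12|A|^2$, and let $\Pi$ be the projection onto $P$. We write vectors in $N$ as $V=(\xi,w,z)$.

By \eqref{eq:round} we have $\int_\Sigma\kappa>0$, so we may define $\mu=\int_\Sigma|\beta|^2\big/\int_\Sigma\kappa$. The function $\mu\kappa-|\beta|^2$ has integral zero. Hence there is a real $1$-form $\theta$ with
\begin{equation}
\label{eq:theta}
d\theta(e_1,e_2)=\mu\kappa-|\beta|^2.
\end{equation}
Put $\omega(X)=\beta(X)-\beta(X)^*$, a skew-Hermitian endomorphism of $P\oplus W$, extended by zero on $Z$. For small $\eta>0$, define normal data by
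\begin{equation}
\label{eq:twisted}
\nabla^\eta=\nabla+\eta\,\omega+i\eta^2\theta\,\Pi,\qquad A^\eta=\sqrt{1-\mu\eta^2}\;A.
\end{equation}
The splitting $N=(P\oplus W)\oplus Z$ is parallel for $\nabla^\eta$, and Lemma~\ref{lem:complex} applies to the first summand. We mark the associated objects with a superscript $\eta$. From now on, $C$ denotes constants that are independent of $\eta$.

\begin{lemma}
\label{lem:estimates}
Let $b=\beta(e_1):P\to W$. On $P\oplus W$ we have
\begin{equation}
\label{eq:F}
F^\eta=2\eta^2\,bb^*+\eta^3\Psi,
\end{equation}
where $\Psi$ is independent of $\eta$ and maps $P$ to $W$ and $W$ to $P$. Moreover, for $V=(\xi,w,z)$ and $V'=(\xi',w',z')$,
\begin{align}
|\Omega^\eta(e_1,e_2)-1|&\leq C\eta^2,\label{eq:est1}\\
|\Omega^\eta(e_a,V)|&\leq C\left(\eta^2|\xi|+\eta|w|\right),\label{eq:est2}\\
|\Omega^\eta(V,V')|&\leq C\left(\eta^2|w||w'|+\eta^3|\xi||w'|+\eta^3|w||\xi'|\right).\label{eq:est3}
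\end{align}
\end{lemma}

\begin{proof}
Since $\beta$ has type $(0,1)$, we have $\omega(e_1)=b-b^*$ and $\omega(e_2)=-i(b+b^*)$. Therefore
\[
i[\omega(e_1),\omega(e_2)]=2(bb^*-b^*b)=2bb^*-|\beta|^2\Pi.
\]
We also have $d^\nabla\omega=0$ and $\nabla\Pi=0$, and the commutators $[\omega(e_a),\Pi]$ exchange $P$ and $W$. By \eqref{eq:round} and the flatness of $W$, the unperturbed connection has $\Theta=\kappa\Pi$. So the curvature of $\nabla^\eta$ is given by
\[
\Theta^\eta=\kappa\Pi-\eta^2\left(d\theta(e_1,e_2)+|\beta|^2\right)\Pi+2\eta^2bb^*+\eta^3\Psi,
\]
with $\Psi$ as in the statement. By \eqref{eq:theta}, the first two terms add up to $(1-\mu\eta^2)\kappa\Pi=\frac12|A^\eta|^2\Pi$. This proves \eqref{eq:F}. Lemma~\ref{lem:complex} and the flatness of $Z$ then give \eqref{eq:est3}.

By \eqref{eq:gauss} and \eqref{eq:round}, $\Omega^\eta(e_1,e_2)=1-\mu\eta^2\kappa$, which gives \eqref{eq:est1}. Finally, the right side of \eqref{eq:codazzi} vanishes for $(\nabla,A)$, and $A^\eta$ is a constant multiple of $A$. So for $(\nabla^\eta,A^\eta)$ it consists only of terms in which $\eta\omega$ or $i\eta^2\theta\Pi$ is applied to a value of $A^\eta$. These values lie in $P$, and $\omega$ maps $P$ to $W$. This gives \eqref{eq:est2}.
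\end{proof}

\begin{remark}
The constant $\mu$ and the form $\theta$ are there to make the $P$-to-$P$ block of $F^\eta$ vanish. Without them that block would be $-\eta^2|\beta|^2$, which is of the same order as the gain in \eqref{eq:gap}.
\end{remark}

\subsection{A compatible positive curvature tensor}

We can now prove Theorem~\ref{thm:model}, which we recall.

\ThmModel*

\begin{proof}
Fix $s$ so small that the connections on $W$ and $Z$ are within $\varepsilon/2$ of the trivial ones in $C^2$. Then fix $\beta$, $\mu$ and $\theta$ as above. For small $\eta$, the data \eqref{eq:twisted} are within $\varepsilon$ of the original data.

Define $B:N\to N$ by
\[
B(\xi,w,z)=(\eta^3\xi,\;\eta w,\;\eta z).
\]
The bivectors of $T\Sigma\oplus N$ split as $\Lambda^2T\Sigma\oplus(T\Sigma\wedge N)\oplus\Lambda^2N$. Let $\nu$ be the area form of $\Sigma$. Define a symmetric form $R$ on bivectors by
\begin{align*}
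R(e_1\wedge e_2,\cdot)&=\Omega^\eta,\\
R(X\wedge V,Y\wedge V')&=\ip{X,Y}\ip{BV,V'}+\tfrac12\nu(X,Y)\,\Omega^\eta(V,V'),\\
R(X\wedge V,\tau)&=0,\\
R(\tau,\tau')&=\ip{\tau,\tau'},
\end{align*}
where $X,Y\in T\Sigma$, $V,V'\in N$ and $\tau,\tau'\in\Lambda^2N$. The Bianchi sum of a symmetric form on bivectors is a $4$-form. Here it vanishes on three or four tangent vectors because $T\Sigma$ has rank two, and on three or four normal vectors by the last two formulas. In the remaining case,
\[
R(X,Y,V,V')+R(Y,V,X,V')+R(V,X,Y,V')=\left(1-\tfrac12-\tfrac12\right)\nu(X,Y)\,\Omega^\eta(V,V')=0.
\]
So $R$ is a curvature tensor, and it is compatible with $(\nabla^\eta,A^\eta)$.

\emph{Positivity of $R$.} Write a bivector as $\sigma=t\,e_1\wedge e_2+e_1\wedge V_1+e_2\wedge V_2+\tau$, where $V_a=(\xi_a,w_a,z_a)$ and $\tau\in\Lambda^2N$. Put
\[
S=t^2+\ip{BV_1,V_1}+\ip{BV_2,V_2}+|\tau|^2.
\]
Then $\eta^3|\sigma|^2\leq S\leq|\sigma|^2$, and
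\[
R(\sigma,\sigma)-S=\left(\Omega^\eta(e_1,e_2)-1\right)t^2+2t\left(\Omega^\eta(e_1,V_1)+\Omega^\eta(e_2,V_2)+\Omega^\eta(\tau)\right)+\Omega^\eta(V_1,V_2).
\]
We have
\[
|t|,\,|\tau|\leq S^{1/2},\qquad|\xi_a|\leq\eta^{-3/2}S^{1/2},\qquad|w_a|\leq\eta^{-1/2}S^{1/2}.
\]
Inserting these into Lemma~\ref{lem:estimates} gives
\[
|\Omega^\eta(e_a,V_a)|\leq C\eta^{1/2}S^{1/2},\qquad|\Omega^\eta(\tau)|\leq C\eta^2S^{1/2},\qquad|\Omega^\eta(V_1,V_2)|\leq C\eta S.
\]
Together with \eqref{eq:est1}, this shows that $|R(\sigma,\sigma)-S|\leq C\eta^{1/2}S$. Hence for small $\eta$ the eigenvalues of $R$ lie in $(0,1+\varepsilon)$.

\emph{Positivity of $Q$.} We have $\sum_aR(e_a,V,e_a,V)=2\ip{BV,V}$. So \eqref{eq:index} and \eqref{eq:complex} give
\[
Q(V)=2\norm{\db^\eta(\xi,w)}^2+\int_\Sigma\ip{F^\eta(\xi,w),(\xi,w)}+\norm{\nabla z}^2-2\eta^3\norm{\xi}^2-2\eta\norm{w}^2-2\eta\norm{z}^2.
\]
The $(0,1)$-part of $\omega$ is $\beta$, so
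\[
\db^\eta(\xi,w)=\left(\db\xi+i\eta^2\theta^{0,1}\xi,\;\db w+\eta\beta\xi\right).
\]
Lemma~\ref{lem:extension} therefore yields
\[
2\norm{\db^\eta(\xi,w)}^2\geq c\left(\eta^2\norm{\xi}^2+\norm{w}^2\right)-C\eta^4\norm{\xi}^2.
\]
By \eqref{eq:F} we have $F^\eta\geq-C\eta^3$, since $bb^*\geq0$. Using \eqref{eq:gapZ} as well, we conclude that
\[
Q(V)\geq(c\eta^2-C\eta^3)\norm{\xi}^2+(c-C\eta)\left(\norm{w}^2+\norm{z}^2\right)
\]
with $c>0$ independent of $\eta$. For small $\eta$ this is positive definite.
\end{proof}

\subsection{Proof of the main result}

To pass from Theorem~\ref{thm:model} to a metric on a sphere we need three further facts. The first is a quantitative form of Bryant's existence theorem, and is proved in Appendix~\ref{app:superminimal}. By a \emph{coincidence} of a map $f$ we mean a pair $x\neq x'$ with $f(x)=f(x')$.

\begin{restatable}{proposition}{PropBryant}
\label{prop:bryant}
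Let $\Sigma$ have genus $\gamma\geq2$, and suppose that it is the normalization of a plane curve of degree $\delta$ whose only singularities are nodes. Then there is a conformal superminimal immersion $f:\Sigma\to S^4$ with finitely many coincidences, whose normal bundle $P$ satisfies $\dim H^0(P)=6\delta+5(\gamma-1)$.
\end{restatable}

The other two concern changes of metric near a surface, and are proved in Appendix~\ref{app:metric}.

\begin{restatable}{proposition}{PropData}
\label{prop:data}
Let $f:\Sigma\to S^4\subset S^n$, where $n\geq5$, be a minimal isometric immersion with finitely many coincidences, and let $\varepsilon>0$. Then all normal data sufficiently close in $C^2$ to those of $f$ in $S^n$ are isomorphic to the normal data of an isometric embedding $\Sigma\to(S^n,g)$, for some smooth metric $g$ with $\norm{g-g_0}_{C^2}<\varepsilon$.
\end{restatable}

\begin{restatable}{proposition}{PropCurvature}
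\label{prop:curvature}
Let $\Sigma$ be an embedded minimal surface in a closed Riemannian manifold $(M,g)$, and let $R'$ be a curvature tensor on $TM|_\Sigma$ compatible with its normal data. Suppose that the eigenvalues of $R'$, and those of the curvature operator of $g$, lie in an open interval $J$. Then there are smooth metrics $g'$, arbitrarily close to $g$ in $C^1$, which agree with $g$ to first order along $\Sigma$, have curvature tensor $R'$ along $\Sigma$, and have all eigenvalues of their curvature operators in $J$.
\end{restatable}

These combine to give the main result, stated again below.

\ThmMain*

\begin{proof}
Suppose that $\Sigma$ is the normalization of a nodal plane curve of degree $\delta$, and take $f$ from Proposition~\ref{prop:bryant}. Give $\Sigma$ the induced metric. Let
\begin{equation}
\label{eq:dimension}
n=4+2m+k,\qquad\text{where}\quad m\geq5+\frac{6\delta}{\gamma-1}\quad\text{and}\quad k\in\{0,3\}.
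\end{equation}
Theorem~\ref{thm:model} provides normal data $(\nabla',A')$, as close as we like to those of $f$ in $S^n$, and a compatible tensor $R'$ with eigenvalues in $(0,1+\varepsilon)$ and positive definite index form.

By Proposition~\ref{prop:data}, we may assume that $(\nabla',A')$ are the normal data of an isometric embedding of $\Sigma$ in $(S^n,g_1)$. Here $g_1$ is so close to $g_0$ in $C^2$ that $\norm{g_1-g_0}_{C^1}<\varepsilon/2$ and its curvature operator has eigenvalues in $(0,1+\varepsilon)$. Proposition~\ref{prop:curvature} now gives a metric $g$ satisfying (1) and (2), in which $\Sigma$ has the same induced metric and normal data, and whose curvature tensor along $\Sigma$ is $R'$. Since $A'$ is trace-free, $\Sigma$ is minimal. Its second variation is the index form of $(\nabla',A',R')$, so it is strictly stable.

It remains to evaluate \eqref{eq:dimension}. By Halphen's theorem, every $\Sigma$ of genus $\gamma\geq2$ embeds in $\CP^3$ with degree $\gamma+3$, and a generic projection of this curve is a nodal plane curve of the same degree \cite[IV.6.1 and IV.3.10]{Hartshorne}. With $\delta=\gamma+3$ the condition on $m$ reads $m\geq11+24/(\gamma-1)$, which holds for all $m\geq35$. This covers every $n\geq76$. For a smooth plane curve we have $\gamma-1=\delta(\delta-3)/2$, and the condition reads $m\geq5+12/(\delta-3)$. If $\delta\geq15$, we may take $m=6$ and $k=0$, so that $n=16$.
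\end{proof}

\appendix

\section{Superminimal Surfaces of Controlled Area}
\label{app:superminimal}

This appendix proves Proposition~\ref{prop:bryant}.

\PropBryant*

We use the following facts about the twistor fibration $\pi:\CP^3\to S^4$, for which we refer to \cite{Bryant}. It is a Riemannian submersion onto the unit sphere when the Fubini--Study metric is scaled so that lines have area $4\pi$. Its fibres are lines. In suitable coordinates, its horizontal distribution is the kernel of
\[
\vartheta=z_0\,dz_3-z_3\,dz_0+z_1\,dz_2-z_2\,dz_1.
\]
If $\Phi:\Sigma\to\CP^3$ is a horizontal holomorphic immersion, then $\pi\circ\Phi$ is a conformal superminimal immersion. The lifting of plane curves below is also Bryant's; we repeat it in order to keep track of the degree.

\begin{proof}[Proof of Proposition~\ref{prop:bryant}]
Choose generic affine coordinates $(u,v)$ in the plane. Then the line at infinity meets the curve transversally at $\delta$ smooth points, none of which is the vertical direction. Moreover, no vertical line is an inflectional tangent or is tangent to two branches of the curve. Put $p=dv/du$ and
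\[
\Phi=[1:u:p:2v-up].
\]
This is horizontal, since $d(2v-up)+u\,dp-p\,du=0$. To see that it is an embedding, we distinguish three kinds of points.
\begin{itemize}
\item At a finite point with $du\neq0$, the function $u$ is a local coordinate. The value of $\Phi$ determines $(u,v,p)$, and the two branches at a node have different slopes.
\item At a point with vertical tangent, $1/p$ is a local coordinate vanishing there, and $\Phi=[0:0:1:-u]$. Different such points have different values of $u$.
\item At a point at infinity, $1/u$ is a local coordinate vanishing there, and $\Phi=[0:1:0:p]$, where $p$ is the slope of the asymptote. Different such points have different slopes.
\end{itemize}
Thus $\Phi$ is an injective immersion. It meets the plane $z_0=0$ transversally, exactly at the points of the last two kinds. By the Riemann--Hurwitz formula for $u$, there are $2\delta+2\gamma-2$ vertical tangents. Hence $\Phi$ has degree $d=3\delta+2\gamma-2$.

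The group $G=\mathrm{Sp}(4,\C)$ preserving $d\vartheta$ maps horizontal curves to horizontal curves. By Witt's theorem, it acts transitively on the open set $\mathcal O\subset\CP^3\times\CP^3$ of pairs that are not orthogonal for the symplectic form $d\vartheta$. The fibres of $\pi$ are transverse to $\ker\vartheta$. So the pairs of distinct points in a common fibre lie in $\mathcal O$, and they form a submanifold $\mathcal Z$ of real codimension $4$.

Let $Y=(\Phi\times\Phi)^{-1}(\mathcal O)$, an open subset of $\Sigma\times\Sigma$. By parametric transversality, for almost every $T\in G$ the map $T\Phi\times T\Phi:Y\to\mathcal O$ is transverse to $\mathcal Z$. Fix such a $T$ and let $f=\pi\circ T\circ\Phi$. Since $\Phi$ is injective, the coincidences of $f$ form the preimage of $\mathcal Z$, which is discrete because $\dim Y=4$. This set is also compact, because $f$ is an immersion. So it is finite.

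Finally, $f$ has area $4\pi d$. By \eqref{eq:round}, $\deg P=2d+2\gamma-2>2\gamma-2$. The Riemann--Roch theorem gives $\dim H^0(P)=2d+\gamma-1=6\delta+5(\gamma-1)$.
\end{proof}

\section{Changing the Metric near a Surface}
\label{app:metric}

\subsection{Prescribing the normal data}

We first prove Proposition~\ref{prop:data}.

\PropData*

\begin{proof}
\emph{Step 1: separating the sheets.} Let $N$ be the normal bundle of $f$ in $S^n$, and identify $\Sigma$ with its zero section. Let $\mathcal E:N\to S^n$ be the normal exponential map, which is a local diffeomorphism near $\Sigma$, and let $\tilde g=\mathcal E^*g_0$. We will embed a neighbourhood of $\Sigma$ in $(N,\tilde g)$ isometrically into $(S^n,g_1)$, where $g_1$ is arbitrarily close to $g_0$ in $C^2$.

Let $x_1,\dots,x_\ell$ be the points that occur in coincidences. Choose disjoint discs $D_a$ about them. Let $c$ be a smooth function, supported in the interiors of these discs, with $c=a$ near $x_a$. Fix a unit vector $y\in\R^{n+1}$ orthogonal to $S^4$, and let $\rho_a(t)$ be the rotation by angle $t$ from $f(x_a)$ toward $y$. For $v\in N_x$, put
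\[
\mathcal E_t(v)=\rho_a\bigl(tc(x)\bigr)\,\mathcal E(v)\quad\text{if }x\in D_a,\qquad\mathcal E_t(v)=\mathcal E(v)\quad\text{otherwise}.
\]

For small $t>0$, the immersion $f_t=\mathcal E_t|_\Sigma$ is injective. Otherwise there would be coincidences $(x,x')$ of $f_t$, with $t\to0$, converging to a coincidence $(x_a,x_{a'})$ of $f$. Then $\rho_a=\rho_{a'}$, and eventually $\rho_a(t(a-a'))f(x)=f(x')$. The left side has a nonzero component along $y$ and the right side does not, which is a contradiction.

The tensor $\tilde g-\mathcal E_t^*g_0$ is $O(t)$ in $C^2$, and it vanishes away from the fibres over $\Gamma=\supp dc$. The compact set $\Gamma$ contains none of the points $x_a$. So it has a neighbourhood $U$ in $N$ on whose closure $\mathcal E$ is an embedding, and $f(\Gamma)$ is disjoint from $f(\Sigma\setminus U)$. Choose a cutoff function $\chi$, compactly supported in $U$ and equal to $1$ near $\Gamma$, with $\mathcal E(\supp\chi)$ disjoint from $f(\Sigma\setminus U)$. The embedding and disjointness properties persist for $\mathcal E_t$ when $t$ is small. Put
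\[
g_1=g_0+(\mathcal E_t|_U)_*\bigl(\chi\,(\tilde g-\mathcal E_t^*g_0)\bigr).
\]
Then $\mathcal E_t^*g_1=\tilde g$ near $\Sigma$. Thus $f_t$ is an isometric embedding in $(S^n,g_1)$ with the same normal data $(\nabla,A)$ as $f$. Fix $t$ so small that $\norm{g_1-g_0}_{C^2}<\varepsilon/2$.

\emph{Step 2: perturbing the data.} Let $(\nabla+\Xi,A+\alpha)$ be other normal data. Identify a fixed tubular neighbourhood of $f_t(\Sigma)$ with a neighbourhood of the zero section of $N$, and use $\nabla$ to split $T_vN=T_x\Sigma\oplus N_x$ for $v\in N_x$. Define a symmetric tensor by
\[
q_v(X+V,Y+V')=-2\ip{\alpha(X,Y),v}+\ip{\Xi(X)v,V'}+\ip{\Xi(Y)v,V}.
\]
Multiply $q$ by a fixed cutoff function equal to $1$ near $\Sigma$, and add the result to $g_1$ to obtain $g$. Since $q$ vanishes on $\Sigma$, the induced metric and the normal bundle are unchanged. By the Koszul formula, along $\Sigma$ the quantities $\ip{\nabla_XY,V}$ and $\ip{\nabla_XV,V'}$ change by
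\[
-\tfrac12\partial_Vq(X,Y)=\ip{\alpha(X,Y),V}\qquad\text{and}\qquad\tfrac12\bigl(\partial_Vq(X,V')-\partial_{V'}q(X,V)\bigr)=\ip{\Xi(X)V,V'}
\]
respectively. So the new normal data are $(\nabla+\Xi,A+\alpha)$. If $\Xi$ and $\alpha$ are small enough in $C^2$, then $\norm{g-g_1}_{C^2}<\varepsilon/2$.
\end{proof}

\subsection{Prescribing the curvature}

Proposition~\ref{prop:curvature} is an instance of M.~Gromov's local flexibility lemma, in the form proved by C.~B\"ar and B.~Hanke \cite{BarHanke}. Our curvature condition is convex, so a direct proof is short.

\PropCurvature*

\begin{proof}
Let $R$ be the curvature tensor of $g$, and let $D=R'-R$ along $\Sigma$. Both $R$ and $R'$ are compatible with the normal data, so $D(X,Y,\cdot,\cdot)=0$ for tangent vectors $X$ and $Y$. On a tubular neighbourhood, split as in the previous proof, define
\[
q_v(X+V,Y+V')=-D(X,v,Y,v)-\tfrac23\bigl(D(X,v,V',v)+D(Y,v,V,v)\bigr)-\tfrac13D(V,v,V',v).
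\]
This tensor is $O(r^2)$, where $r=|v|$ is the distance to $\Sigma$. Hence adding it to $g$ changes the curvature along $\Sigma$ by
\[
\dot R_{ijkl}=-\tfrac12\left(\partial_i\partial_kq_{jl}+\partial_j\partial_lq_{ik}-\partial_i\partial_lq_{jk}-\partial_j\partial_kq_{il}\right),
\]
where only second derivatives in two normal directions contribute. With $a,b$ tangent and $\lambda,\mu,\nu$ normal indices, we find $\dot R_{ab\cdot\cdot}=0$ and
\begin{align*}
\dot R_{a\lambda b\mu}&=\tfrac12\left(D_{a\lambda b\mu}+D_{a\mu b\lambda}\right)=D_{a\lambda b\mu},\\
\dot R_{a\lambda\mu\nu}&=\tfrac13\left(2D_{a\lambda\mu\nu}+D_{a\nu\mu\lambda}+D_{a\mu\lambda\nu}\right)=D_{a\lambda\mu\nu}.
\end{align*}
Both lines use the Bianchi identity, and the first also uses $D_{ab\lambda\mu}=0$. The components with four normal indices agree by the usual expansion of a metric in normal coordinates. Thus $\dot R=D$.

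Fix a smooth function $\varphi:\R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For small $s,\rho>0$, put
\[
\chi=\varphi\bigl(s\log(r/\rho)\bigr),\qquad g'=g+\chi q.
\]
The function $\chi$ equals $1$ near $\Sigma$ and vanishes for $r\geq\rho$. It satisfies $|\nabla\chi|\leq Cs/r$ and $|\nabla^2\chi|\leq Cs/r^2$. Hence $\norm{g'-g}_{C^1}=O(\rho)$ and $\nabla^2(\chi q)=\chi\nabla^2q+O(s)$. At a point over $x\in\Sigma$ with $r<\rho$, the curvature tensor of $g'$ is therefore
\[
(1-\chi)R_x+\chi R'_x+O(s+\rho).
\]
Convex combinations of $R_x$ and $R'_x$ have their eigenvalues in a fixed compact subset of $J$. So $g'$ has all the required properties once $s$ and $\rho$ are small.
\end{proof}

\end{document}
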